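\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\boldsymbol{E}}
\newcommand{\Pb}{\boldsymbol{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\CM}{\mathfrak{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title{Error analysis for approximations to one-dimensional\\ fractional SDEs with a boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

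\begin{document}
\maketitle

\begin{abstract}
We determine asymptotic error distributions of approximation schemes for one-dimensional stochastic differential equations driven by fractional Brownian motion in the presence of a boundary, for every Hurst parameter $0<H<1$. For reflected equations and for the minimum of the solution, the error has exact order $n^{-H}$. Its limit is a functional of fractional Brownian motion conditioned to stay positive, which we construct. For absorbed equations we find the leading term of the weak error and the shift of the boundary which removes it. The proofs combine a perturbation representation of the schemes with a decorrelation estimate between distant scales which is uniform in the conditioning. This estimate also yields the conjecture of Dieker and Yakir on discrete Pickands constants for $0<H<1$, and the exact asymptotics of the persistence probability of fractional Brownian motion.
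\end{abstract}

\section{Introduction}

Let $B$ be a one-dimensional fractional Brownian motion (fBm) with Hurst parameter $0<H<1$. This paper is concerned with the stochastic differential equation (SDE)
\begin{align}\label{eq:free}
X_t=\xi+\int_0^t b(X_s)\,ds+\int_0^t\sigma(X_s)\,d^\circ B_s,\qquad t\in[0,1],
\end{align}
and, for $\xi\ge0$, with its version reflected at the origin,
\begin{align}\label{eq:refl}
X_t=\xi+\int_0^t b(X_s)\,ds+\int_0^t\sigma(X_s)\,d^\circ B_s+L_t\ge0,\qquad t\in[0,1].
\end{align}
Here $L$ is continuous and nondecreasing, starts from zero, and increases only when $X=0$. Both equations are understood as limits of the equations driven by smooth approximations of $B$. We discretize them on the grid $\{k/n\}$ and ask for the exact rate and the limit of the error in three problems: reflection, the minimum of the solution, and absorption at a given level.

Without a boundary, error distributions have been studied in depth. Neuenkirch-Nourdin \cite{NN} and Gradinaru-Nourdin \cite{GN} analyzed the Euler, Milstein type and Crank-Nicolson schemes in dimension one. Aida-Naganuma \cite{AN} included a drift term in the last two schemes for $1/3<H\le1/2$, by writing the approximation as an exact solution driven by a perturbed path. Ueda \cite{Ueda} reached smaller values of $H$. Multidimensional equations are treated by Hu-Liu-Nualart \cite{HLN}, Liu-Tindel \cite{LT} and Aida-Naganuma \cite{AN2}. In these works the error is a sum of many small one-step errors, and its limit comes from a law of large numbers or a central limit theorem.

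A boundary changes the mechanism. The error is now created in a few steps around a minimum of the path, which the grid misses. For reflected Brownian motion, Asmussen-Glynn-Pitman \cite{AGP} proved that the rate is $n^{-1/2}$ and expressed the limit by the three-dimensional Bessel process. The mean of that limit is the constant $0.5826\ldots$ in the boundary corrections of Siegmund \cite{Si}, Broadie-Glasserman-Kou \cite{BGK} and Gobet-Menozzi \cite{GM}. Ivanovs \cite{Iv} obtained the corresponding limit for L\'evy processes. These results rest on path decompositions and renewal theory, which are not available for $H\neq1/2$.

We turn to what is known for fBm. Reflected rough equations were solved by Aida \cite{Aida}, and uniqueness in dimension one is due to Deya et al.\ \cite{DGHT}. For the error of the minimum we know only of bounds, even for $X=B$; see Borovkov et al.\ \cite{BMNZ}. Dieker-Yakir \cite{DY} conjectured that the discretization error of the Pickands constant is asymptotic to a constant times the $H$-th power of the mesh. Bisewski-Jasnovidov \cite{BJ} confirmed this for $H=1/2$ and proved the upper bound in general, with a logarithmic loss for $H>1/2$. The obstacle is to understand fBm conditioned to stay positive. Molchan \cite{Mo} found the exponent of the persistence probability, and the remaining factor was bounded by powers of the logarithm in \cite{Au,AGPe}. Aurzada-Buck-Kilian \cite{ABK} constructed a limit process in which the conditioning is replaced by a particular penalization.

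In this paper we construct the conditioned process and solve the three problems for all $0<H<1$. The idea is as follows. Seen from its minimum on the grid, $B$ is a Gaussian process conditioned on an orthant, so its law is log-concave. We show that this law behaves like a system with short-range interaction in the variable $\log|t|$. Two estimates are needed, both independent of the number of constraints. The first bounds the total force which the constraints exert on one dyadic scale. The second says that distant scales are almost uncorrelated. For the latter we use the Helffer-Sj\"ostrand formula \cite{HS} with a weight, in the manner of Combes-Thomas \cite{CT}; the new point is that power weights are compatible with the covariance of fBm. To pass from $B$ to the schemes, we adapt the perturbation method of \cite{AN}.

The paper is arranged as follows. Section~\ref{sec:main} defines the schemes and states the results. Section~\ref{sec:sde} contains preliminaries on the SDEs. In Section~\ref{sec:cond} we construct the conditioned process and prove the limit theorem for the minimum of fBm. Section~\ref{sec:refl} deals with the reflected scheme, and Section~\ref{sec:kill} with the minimum and absorption. Appendix~\ref{app:gauss} provides the Gaussian tools. Appendix~\ref{app:two} treats Pickands constants and persistence.

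We fix some notation. The process $B$ is defined on all of $\R$, with covariance $R(s,t)=\frac12(|s|^{2H}+|t|^{2H}-|t-s|^{2H})$. We put $\kappa=H\wedge(1-H)$ and $x^\pm=(\pm x)\vee0$. The space $C(\R)$ carries the topology of locally uniform convergence. We write $\osc_I x$ for the oscillation of $x$ on $I$, and $\|x\|_\alpha$ for the $\alpha$-H\"older norm on $[0,1]$, including the supremum norm. The class $C^k_{\rm bdd}$ consists of the $C^k$ functions which are bounded together with their derivatives. Positive constants $c,C$ may change from line to line.

\section{Main results}\label{sec:main}

Let $\Delta=1/n$, $t_k=k\Delta$ and $z_k=B_{t_{k+1}}-B_{t_k}$. Let $\phi$ be the flow of $\sigma$, so that $\partial_z\phi(x,z)=\sigma(\phi(x,z))$ and $\phi(x,0)=x$. A scheme is specified by a measurable function $\cA(x,z,\Delta)$, defined for $x\in\R$ and small $|z|$ and $\Delta$. All statements on SDEs are made under the following hypothesis.

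\begin{hypothesis}\label{hyp}
We have $b,\sigma\in C^\infty_{\rm bdd}$ and $\inf\sigma>0$. There are an odd integer $q>1/H$ and bounded Lipschitz functions $c_1,c_2$ such that
\begin{align*}
\bigl|\cA(x,z,\Delta)-\phi(x,z)-b(x)\Delta-c_1(x)z\Delta-c_2(x)z^q\bigr|
\le C\bigl(|z|^{q+1}+z^2\Delta+\Delta^2\bigr).
\end{align*}
\end{hypothesis}

By Taylor's formula, the Milstein type scheme and the Crank-Nicolson scheme of \cite{AN} satisfy the inequality with $q=3$. They are therefore covered for $1/3<H<1$. For arbitrary $H$ one may take $\cA=\phi(x,z)+b(x)\Delta$, or replace $\phi$ here by its Taylor polynomial in $z$ of degree $q-1$.

\begin{definition}[The free scheme and the reflected scheme]
Let $n$ be large and $\Omega_n=\{\max_{k<n}|z_k|^q\le\Delta\}$. On $\Omega_n$ we set $\bar X_0=\xi$ and
\begin{align*}
\bar X_{k+1}&=\cA(\bar X_k,z_k,\Delta)&&\text{(free scheme)},\\
\bar X_{k+1}&=\cA(\bar X_k,z_k,\Delta)\vee0&&\text{(reflected scheme)}.
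\end{align*}
Outside $\Omega_n$ we set $\bar X_k=\xi$.
\end{definition}

Since $qH>1$, the probability of $\Omega_n^c$ decays faster than any power of $n$. The first theorem introduces the random variable which appears in all the limits.

\begin{theorem}[Conditioned fBm]\label{thm:cond}
Let $0<H<1$.
\begin{enumerate}
\item As $l,r\to\infty$, the law of $B$ given $\{B_k\ge0$ for all integers $-l\le k\le r\}$ converges weakly in $C(\R)$ to the law of a process $B^{\Z}$. The random variable
\[
V=-\inf_{t\in\R}B^{\Z}_t
\]
has finite moments of all orders.
\item As $N\to\infty$, the law of $B$ given $\{B_t\ge0$ for $2^{-N}\le|t|\le2^N\}$ converges weakly in $C(\R)$ to the law of an $H$-self-similar process $B^{\R}$. Almost surely, $B^{\R}_t>0$ for $t\ne0$ and $B^{\R}_t\to\infty$ as $|t|\to\infty$. If $\tau$ is the minimizer of $B$ on $[0,1]$, then $\epsilon^{-H}(B_{\tau+\epsilon\,\cdot}-B_\tau)$ converges weakly to $B^{\R}$ as $\epsilon\downarrow0$.
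\item $V$ has the law of $\min_{k\in\Z}B^{\R}_{k+U}$, where $U$ is uniform on $[0,1]$ and independent of $B^{\R}$. In particular, $V>0$ almost surely.
\end{enumerate}
\end{theorem}

We set
\[
\beta_H=\E[V]\in(0,\infty),\qquad \mathsf w=\sigma b'-\sigma'b.
\]
Let $X$ solve \eqref{eq:refl}. If $X$ has a zero in $[0,t]$, we denote the last one by $\ell_t$ and put
\[
\Theta_t=\sigma(X_t)\exp\Bigl(\int_{\ell_t}^t\Bigl[\frac{\mathsf w}{\sigma}\Bigr](X_u)\,du\Bigr).
\]
Otherwise we put $\Theta_t=0$.

\begin{theorem}[Reflection]\label{thm:refl}
Let $0<H<1$. Let $X$ solve \eqref{eq:refl}, let $\bar X$ be the reflected scheme, and set $\mathcal E^n_t=n^H(X_{\lfloor nt\rfloor/n}-\bar X_{\lfloor nt\rfloor})$. For $0<s_1<\dots<s_d\le1$, we have
\[
\lim_{n\to\infty}(B,\mathcal E^n_{s_1},\dots,\mathcal E^n_{s_d})=(B,\Theta_{s_1}V_1,\dots,\Theta_{s_d}V_d)
\]
weakly. Here, given $B$, an independent copy of $V$ is attached to each excursion of $X$ away from $0$, and $V_i$ is the copy attached to the excursion containing $s_i$. Moreover, $\mathcal E^n_t$ is bounded in every $L^p$, and for $f\in C^2_{\rm bdd}$,
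\[
\lim_{n\to\infty}n^H\bigl\{\E[f(X_1)]-\E[f(\bar X_n)]\bigr\}=\beta_H\,\E[f'(X_1)\Theta_1].
\]
\end{theorem}

\begin{theorem}[Minimum]\label{thm:min}
Let $0<H<1$. Let $X$ solve \eqref{eq:free} and let $\bar X$ be the free scheme. Then
\[
\lim_{n\to\infty}\Bigl(B,\;n^H\bigl\{\min_{k\le n}\bar X_k-\min_{[0,1]}X\bigr\}\Bigr)=\Bigl(B,\;\sigma\bigl(\min_{[0,1]}X\bigr)V\Bigr)
\]
weakly, where $V$ is independent of $B$. All moments of the second component converge.
\end{theorem}

\begin{theorem}[Absorption]\label{thm:kill}
In the setting of Theorem~\ref{thm:min}, let $f\in C^1_{\rm bdd}$ and $u(a)=\E[f(X_1);\min_{[0,1]}X>a]$. Then $u$ is $C^1$ on $(-\infty,\xi)$. For $a<\xi$ and $\beta\in\R$,
\[
\E\Bigl[f(\bar X_n);\ \min_{k\le n}\bar X_k>a+\beta\sigma(a)n^{-H}\Bigr]
=u(a)+(\beta-\beta_H)\sigma(a)u'(a)\,n^{-H}+o(n^{-H}).
\]
\end{theorem}

The last theorem concerns fBm itself. Let $W_t=\sqrt2B_t-|t|^{2H}$. The Pickands constant and its discrete version with mesh $\Delta>0$ are
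\[
\mathcal H=\lim_{T\to\infty}\frac1T\E\Bigl[\max_{[0,T]}e^{W}\Bigr],\qquad
\mathcal H^\Delta=\lim_{T\to\infty}\frac1T\E\Bigl[\max_{[0,T]\cap\Delta\Z}e^{W}\Bigr].
\]

\begin{theorem}[Pickands constants and persistence]\label{thm:two}
Let $0<H<1$.
\begin{enumerate}
\item $\displaystyle\lim_{\Delta\downarrow0}\Delta^{-H}(\mathcal H-\mathcal H^\Delta)=\sqrt2\,\beta_H\mathcal H$.
\item There are $K_H\in(0,\infty)$ and $\delta>0$ such that, as $T\to\infty$,
\[
\Pb(B_t\ge-1\text{ for }0\le t\le T)=K_HT^{H-1}\bigl(1+O(T^{-\delta})\bigr).
\]
\end{enumerate}
\end{theorem}

Some comments are in order.
\begin{enumerate}
\item For $H=1/2$, the process $B^{\R}$ is the two-sided three-dimensional Bessel process, $V$ is the limit in \cite{AGP}, and $\beta_{1/2}=-\zeta(1/2)/\sqrt{2\pi}$. We have no closed formula for $\beta_H$ when $H\ne1/2$.
\item Theorem~\ref{thm:kill} with $\beta=0$ gives the bias of the uncorrected scheme. The choice $\beta=\beta_H$ removes its leading term, whatever $b$ and $f$ are. This extends the boundary correction of \cite{Si,BGK} to fractional SDEs.
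\item The limits do not depend on the scheme, because the interior errors found in \cite{AN} for the Milstein type and Crank-Nicolson schemes are $o(n^{-H})$. The Euler scheme is not covered for general $\sigma$; its interior error $n^{1-2H}$ is larger than $n^{-H}$.
\item Theorem~\ref{thm:min} with $X=B$ gives $\E[\max_{[0,1]}B]-\E[\max_kB_{k/n}]\sim\beta_Hn^{-H}$. Theorem~\ref{thm:two}~(1) is the conjecture of \cite{DY} in the range $0<H<1$, with the limit identified.
\end{enumerate}

\section{Preliminaries on SDEs}\label{sec:sde}

In this section and in Sections~\ref{sec:refl} and \ref{sec:kill}, $O(\Delta^a)$ denotes a random variable whose $L^p$ norm is at most $C_p\Delta^a$ for every $p<\infty$.

\subsection{Solutions and a change of measure}

Set $F(x)=\int_0^xdu/\sigma(u)$, $G=F^{-1}$, $\tilde b=(b/\sigma)\circ G$ and $y=F(\xi)$. Then $G'=\sigma\circ G$ and $\tilde b'=(\mathsf w/\sigma)\circ G$. Let $\Gamma$ be the identity in the case of \eqref{eq:free}, and the Skorokhod map $\Gamma(x)_t=x_t+(\min_{[0,t]}x)^-$ in the case of \eqref{eq:refl}. By Picard iteration, the equation
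\begin{align}\label{eq:Z}
Z_t=y+\int_0^t\tilde b(Y_s)\,ds+B_t,\qquad Y=\Gamma(Z),
\end{align}
has a unique solution for every continuous driver, and the solution is Lipschitz in the driver for the supremum norm. For smooth drivers, $X=G(Y)$ is the classical solution of \eqref{eq:free} or \eqref{eq:refl}. We take $X=G(Y)$ as the definition in general. For \eqref{eq:free} and $H>1/3$, this is the solution in the Russo-Vallois sense \cite[Section~3.3]{AN}.

For $\alpha<H$ we have $\|Y\|_\alpha\le C(1+\|B\|_\alpha)$. The total variation of $Y-B$ is at most $C(1+\max_{[0,1]}|B|)$.

We recall some facts from \cite[Chapter~5]{Nu} and \cite{NO}. On $[0,1]$, $B$ is the image of a Brownian motion under a Volterra operator with causal inverse. Let $\CM$ be its Cameron-Martin space. For an adapted $\CM$-valued process $k$, the divergence $\boldsymbol\delta(k)$ is an It\^o integral with quadratic variation $\|k\|_\CM^2$. Under Novikov's condition, $B-k$ is an fBm for the measure with density $\exp(\boldsymbol\delta(k)-\frac12\|k\|_\CM^2)$. Finally, if $k_0=0$, then
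\begin{align}\label{eq:CM}
\|k\|_\CM\le C\|\dot k\|_\alpha\qquad\text{for }(H-\tfrac12)^+<\alpha<H.
\end{align}

\begin{lemma}\label{lem:girsanov}
The law of $Z-y$ is equivalent to that of $B$ on $[0,1]$, and its density belongs to every $L^p$.
\end{lemma}

\begin{proof}
Let $\dot k=\tilde b(\Gamma(y+B))$ and $(H-\frac12)^+<\alpha<\alpha'<H$. Since $\tilde b$ is bounded and Lipschitz, $\|\dot k\|_\alpha\le C(1+\|B\|_{\alpha'}^{\alpha/\alpha'})$. By \eqref{eq:CM} and Fernique's theorem, $\|k\|_\CM^2$ has exponential moments of all orders. Hence the Girsanov density lies in every $L^p$. Under the new measure, $y+B$ solves \eqref{eq:Z} driven by the fBm $B-k$.
\end{proof}

\subsection{Weighted sums}

The following estimate of discrete Young type replaces the limit theorems for Hermite variations used in \cite{AN}.

\begin{lemma}\label{lem:sum}
Let $\eta_k$ be either $(\Delta^{-H}z_k)^l$ with $l$ odd, or $\Delta^{-1-H}\int_{t_k}^{t_{k+1}}(B_s-B_{t_k})\,ds$. For bounded Lipschitz $f$ and $\epsilon>0$,
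\[
\max_{K\le n}\Bigl|\sum_{k<K}f(Y_{t_k})\eta_k\Bigr|=O(\Delta^{\kappa-1-\epsilon}).
\]
\end{lemma}

\begin{proof}
The sequence $\eta$ is centered and stationary. Its covariance at lag $k\ge1$ is bounded by $Ck^{2H-2}$, and vanishes if $H=1/2$. Put $\vartheta=H\vee\frac12$. By hypercontractivity, $\|\sum_{i\le k<j}\eta_k\|_{L^p}\le C_p(j-i)^\vartheta$. As $p$ is arbitrary,
\[
\Xi:=\max_{0\le i<j\le n}(j-i)^{-\vartheta}\Bigl|\sum_{i\le k<j}\eta_k\Bigr|=O(\Delta^{-\epsilon/2}).
\]
Set $a_{ij}=f(Y_{t_i})\sum_{i\le k<j}\eta_k$. For $i<i'<j$ and $\alpha<H$,
\[
|a_{ij}-a_{ii'}-a_{i'j}|\le C\,\Xi\,\|Y\|_\alpha\Delta^\alpha(j-i)^{\alpha+\vartheta}.
\]
Bisect $\{0,\dots,K-1\}$ repeatedly. At stage $s$ we split at most $2^s$ blocks, each of length at most $2n2^{-s}$. Summing over $2^s\le2n$, we bound the sum in the statement by $C\,\Xi(1+\|Y\|_\alpha)(n^\vartheta+n^{1-\alpha})\log(2n)$. Since $\vartheta\vee(1-H)=1-\kappa$, it remains to take $\alpha$ close to $H$.
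\end{proof}

\section{Conditioned fBm and the error of the minimum}\label{sec:cond}

In this section $\Delta>0$ is any real number. For a compact interval $I$ which meets $\Delta\Z$ and a continuous path $x$, define
\[
D_\Delta(I;x)=\Delta^{-H}\Bigl(\min_{I\cap\Delta\Z}x-\min_Ix\Bigr).
\]
We say that random vectors $D_\Delta$ converge \emph{mixingly} to $D$ if $\E[K\varphi(D_\Delta)]\to\E[K]\E[\varphi(D)]$ for all integrable $K$ and all bounded continuous $\varphi$. This property survives an absolutely continuous change of measure. It implies joint weak convergence with $B$, the limit being independent of $B$.

\begin{theorem}\label{thm:D}
We have $\|D_\Delta(I;B)\|_{L^p}\le C_p$ for all $I$, $\Delta$ and $p<\infty$. If $I_1,\dots,I_d$ are nondegenerate compact intervals with disjoint interiors, then $(D_\Delta(I_i;B))_{i=1}^d$ converges mixingly, as $\Delta\downarrow0$, to a vector of independent copies of $V$.
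\end{theorem}

By Lemma~\ref{lem:girsanov}, the same assertions then hold for $D_\Delta(I;Z)$ with $I\subset[0,1]$.

We use freely that the minimizer of $B$ on a fixed compact interval is almost surely unique \cite[Lemma~2.6]{KP}. It is an interior point by the law of the iterated logarithm. In particular, the minimizers on the grids converge to it.

\subsection{Key lemmas and their consequences}

The dyadic shells are $S_j=\{t;\,2^j\le|t|<2^{j+1}\}$, $j\in\Z$. The mean value theorem gives
\begin{align}\label{eq:R}
|R(s,t)|\le C|st|^H\bigl(|s/t|\wedge|t/s|\bigr)^\kappa .
\end{align}

\begin{definition}
A \emph{barrier} is a function $g:\R\setminus\{0\}\to[-\infty,\infty)$ such that $\T(g)=\{t;\,g_t>-\infty\}$ is finite and $g_t\le|t|^H$ for all $t$. We set
\[
p(g)=\Pb(B\ge g),\qquad \Pb_g=\Pb(\,\cdot\mid B\ge g),\qquad
\lambda_t=-\frac{\partial}{\partial g_t}\log p(g)\ge0\quad(t\in\T(g)),
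\]
and $\lambda_t=0$ for $t\notin\T(g)$.
\end{definition}

Gaussian integration by parts expresses the conditional mean as
\begin{align}\label{eq:mean}
m_t:=\E_g[B_t]=\sum_sR(s,t)\lambda_s,\qquad t\in\R.
\end{align}
By the Brascamp-Lieb inequality (Proposition~\ref{prop:lc}~(2)), $\E_g|(B-m)_t-(B-m)_s|^p\le C_p|t-s|^{pH}$. Kolmogorov's criterion then gives, for every interval $I$,
\begin{align}\label{eq:osc}
\|\osc_I(B-m)\|_{L^p(\Pb_g)}\le C_p|I|^H.
\end{align}
Here and in the rest of this section, constants do not depend on the barrier.

Let $\gamma\in(0,\kappa)$ be given by Lemma~\ref{lem:spec}. A \emph{test function} is a Lipschitz function $\Phi$ of finitely many coordinates $B_t$, $t\neq0$. We put
\[
[\Phi]_\pm=\operatorname*{ess\,sup}\sum_t|t|^{H\pm\gamma}|\partial_t\Phi|.
\]
The next two lemmas are the key to the paper. We prove them in Section~\ref{sec:key}.

\begin{lemma}\label{lem:force}
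For every barrier and every $j\in\Z$, we have $\Lambda_j:=2^{jH}\sum_{t\in S_j}\lambda_t\le C$.
\end{lemma}

\begin{lemma}\label{lem:cov}
For every barrier $g$ and all test functions $\Phi,\Psi$,
\[
|\Cov_g(\Phi,\Psi)|\le\tfrac92\,[\Phi]_+[\Psi]_-.
\]
\end{lemma}

We first draw three consequences from Lemma~\ref{lem:force}.

\begin{lemma}\label{lem:apriori}
Let $g$ be a barrier.
\begin{enumerate}
\item For an interval $I\subset[-r,r]$, we have $\|\osc_IB\|_{L^p(\Pb_g)}\le C_p|I|^H\log(4r/|I|)$. In particular, the family of all $\Pb_g$ is tight in $C(\R)$, and $\|\sup_{S_j}|B|\|_{L^p(\Pb_g)}\le C_p2^{jH}$.
\item If $g'$ is a barrier with $\T(g')=\T(g)$, then
\[
|\log p(g)-\log p(g')|\le C\sum_j2^{-jH}\max_{\T(g)\cap S_j}|g-g'|.
\]
\item Let $g'\le0$ be a barrier with $\T(g')\subset S_j$, and let $A_\eta=\{B\ge g'+\eta2^{jH}\}$. Then $\Pb_g(A_0)\ge c$, and $\Pb_g(A_0\setminus A_\eta)\le C\eta$ for $0<\eta\le1$.
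\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $s,t\in I$ and $u\in S_j$. By the Cauchy-Schwarz inequality, \eqref{eq:R} and $\kappa\le H$,
\[
|R(u,t)-R(u,s)|\le C2^{jH}\min\bigl\{|I|^H,\ r^H2^{-\kappa|j-\log_2r|}\bigr\}.
\]
Sum this against $\lambda_u$. By \eqref{eq:mean} and Lemma~\ref{lem:force}, $\osc_Im\le C|I|^H\log(4r/|I|)$. Now use \eqref{eq:osc} and $B_0=0$.

(2) The segment from $g$ to $g'$ consists of barriers. Differentiate $\log p$ along it and use Lemma~\ref{lem:force}.

(3) For $\eta\le1$, the function $g_\eta=g\vee(g'+\eta2^{jH})$ is a barrier, and $\Pb_g(A_\eta)=p(g_\eta)/p(g)$. By (2), $\log\Pb_g(A_\eta)$ is Lipschitz in $\eta\in(-\infty,1]$ with constant $C$. By (1), $\Pb_g(A_{-C'})\ge1/2$ for a constant $C'$. Both assertions follow.
\end{proof}

Next we show that constraints on distant scales can be forgotten. Let $g^{[N]}$ be equal to $g$ on $\{2^{-N}\le|t|<2^N\}$ and to $-\infty$ elsewhere.

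\begin{lemma}\label{lem:forget}
For every barrier $g\le0$ and every bounded test function $\Phi$,
\[
\bigl|\E_g[\Phi]-\E_{g^{[N]}}[\Phi]\bigr|\le C\bigl(\|\Phi\|_\infty+[\Phi]_++[\Phi]_-\bigr)2^{-\gamma N/2}.
\]
\end{lemma}

\begin{proof}
We pass from $g^{[N]}$ to $g$ by adding the constraints of one shell at a time. Let $g^0$ be the current barrier and $g'$ the restriction of $g$ to the shell $S_j$ being added. In the notation of Lemma~\ref{lem:apriori}~(3), the expectation changes by
\[
\Cov_{g^0}(\Phi,\one_{A_0})\big/\Pb_{g^0}(A_0),
\]
and the denominator is at least $c$. Let
\begin{align}\label{eq:Psi}
\Psi=1\wedge\Bigl\{\eta^{-1}2^{-jH}\min_{t\in\T(g')}(B_t-g'_t)^+\Bigr\}.
\end{align}
Then $\one_{A_\eta}\le\Psi\le\one_{A_0}$ and $[\Psi]_\pm\le C\eta^{-1}2^{\pm\gamma j}$. Replacing $\one_{A_0}$ by $\Psi$ costs at most $C\eta\|\Phi\|_\infty$. We apply Lemma~\ref{lem:cov} to $(\Phi,\Psi)$ if $j\ge N$, and to $(\Psi,\Phi)$ if $j<-N$. This bounds the remaining covariance by $C\eta^{-1}2^{-\gamma|j|}([\Phi]_++[\Phi]_-)$. Choose $\eta=2^{-\gamma|j|/2}$ and sum over $j$.
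\end{proof}

For an interval $J\ni0$, we write $\Pb_J$ for $\Pb_g$, where $g=0$ on $(J\cap\Z)\setminus\{0\}$ and $g=-\infty$ elsewhere. Under $\Pb_J$, the path is unlikely to be negative far from the origin.

\begin{lemma}\label{lem:tail}
For $p\ge1$, $j\ge0$ and every compact interval $J\ni0$,
\[
\bigl\|\sup\nolimits_{J\cap S_j}B^-\bigr\|_{L^p(\Pb_J)}\le C_p2^{-jH/(8p)}.
\]
\end{lemma}

\begin{proof}
Let $O_j$ be the largest oscillation of $B$ on the $2^{j+1}$ intervals $[k,k+1]$ contained in the closure of $S_j$. Lemma~\ref{lem:apriori}~(1) with a large exponent gives $\|O_j\|_{L^p(\Pb_J)}\le C_{p,\epsilon}2^{\epsilon j}$ for every $\epsilon>0$. Rounding a point of $J\cap S_j$ towards zero gives a point of $J\cap S_j\cap\Z$, where $B\ge0$. Hence
\[
\sup_{J\cap S_j}B^-\le O_j\,\one\Bigl\{\min_{J\cap S_j\cap\Z}B<O_j\Bigr\}.
\]
The last event implies $O_j>2^{jH/2}$ or $\min_{J\cap S_j\cap\Z}B<2^{jH/2}$. Both have probability at most $C2^{-jH/2}$, the second by Lemma~\ref{lem:apriori}~(3). We conclude by the Cauchy-Schwarz inequality.
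\end{proof}

\subsection{Proof of Theorems~\ref{thm:cond} and \ref{thm:D}}

\begin{proof}[Proof of Theorem~\ref{thm:cond}~\textup{(1)}]
The measures $\Pb_J$ are tight. For all $J\supset[-2^N,2^N]$ the truncated barrier $g^{[N]}$ is the same. By Lemma~\ref{lem:forget}, $\E_J[\Phi]$ is therefore Cauchy as $J\uparrow\R$ for every bounded test function. This proves the weak convergence. By Fatou's lemma, $B^{\Z}$ satisfies the bound of Lemma~\ref{lem:apriori}~(1) and that of Lemma~\ref{lem:tail} with $J=\R$. Summing over $j$ gives $V\in L^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $\tau_\Delta$ be the minimizer of $B$ on $I\cap\Delta\Z$. For a grid point $t\in I$, the process $\tilde B=\Delta^{-H}(B_{t+\Delta\,\cdot}-B_t)$ is an fBm. Put $J=(I-t)/\Delta$. Up to a null set, $\{\tau_\Delta=t\}=\{\tilde B\ge0\text{ on }J\cap\Z\}$. Thus
\begin{align}\label{eq:palm}
\text{given }\tau_\Delta=t,\quad\tilde B\text{ has law }\Pb_J\quad\text{and}\quad D_\Delta(I;B)=\sup_J\tilde B^-.
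\end{align}
The $L^p$ bound follows from Lemmas~\ref{lem:apriori}~(1) and \ref{lem:tail}.

We prove the convergence for one interval $I$. It suffices to consider bounded Lipschitz $\varphi$, and $K$ a bounded Lipschitz function of $B_{u_1},\dots,B_{u_l}$. Since
\[
B_u=\Delta^H\bigl(\tilde B_{(u-t)/\Delta}-\tilde B_{-t/\Delta}\bigr)
\]
and $\gamma<H$, the variable $K$ is a test function of $\tilde B$ with $[K]_-\le C\Delta^\gamma$, uniformly in $t\in I$. Let $\Phi=\varphi(\sup_{|s|\le2^N}\tilde B_s^-)$. It is a bounded limit of test functions whose seminorms $[\,\cdot\,]_+$ are at most $C_N$. Lemma~\ref{lem:cov} gives
\[
\bigl|\E_J[K\Phi]-\E_J[K]\E_J[\Phi]\bigr|\le C_N\Delta^\gamma.
\]
As $\tau_\Delta$ converges to an interior point of $I$, the interval $(I-\tau_\Delta)/\Delta$ exhausts $\R$. Averaging over $t$ and using Theorem~\ref{thm:cond}~(1), we obtain
\[
\E[K\Phi]\to\E[K]\,\E\Bigl[\varphi\Bigl(\sup_{|s|\le2^N}(B^{\Z}_s)^-\Bigr)\Bigr],
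\]
where $\Phi$ is now evaluated at $t=\tau_\Delta$. By Lemma~\ref{lem:tail}, the error caused by the restriction to $|s|\le2^N$ tends to zero as $N\to\infty$, uniformly in $J\supset[-2^N,2^N]$. This proves the case $d=1$.

Now let $d\ge2$. The minimizers are interior points, so we may shrink the intervals slightly and assume that they are disjoint. We claim that the joint law of the increments of $B$ on $I_1,\dots,I_d$ is equivalent to the product of its marginals. Let $I_d=[u,v]$ lie to the right of a point $u'<u$, and the other intervals to its left. In the Mandelbrot-Van Ness representation, $B_t-B_u$ on $I_d$ is the sum of two independent terms. One is a smooth function determined by the noise before $u'$. The other is an increment of the Riemann-Liouville process started at $u'$. The Cameron-Martin space of that process contains all smooth functions on $[u',v]$ vanishing near $u'$. Hence the conditional laws of the increments on $I_d$, given the noise before $u'$, are all equivalent to one fixed law. The claim follows by induction.

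Under the product law, mixing convergence of the vector follows from the case $d=1$, because product functions are total in $L^1$. It passes to the joint law by absolute continuity. A general $K$ is handled by conditioning on the increments.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}~\textup{(2)} and \textup{(3)}]
Let $\Pb^N$ be the conditional law in (2). The events that $B\ge0$ on $2^{-l}\Z\cap\{2^{-N}\le|t|<2^N\}$ have probability at least $c^{2N}$ by Lemma~\ref{lem:apriori}~(3). As $l\to\infty$, they decrease to the event defining $\Pb^N$. Hence the corresponding laws converge to $\Pb^N$ in total variation, and our estimates pass to $\Pb^N$. By Lemmas~\ref{lem:apriori}~(1) and \ref{lem:forget}, $\Pb^N$ converges weakly to the law of a process $B^{\R}$. Lemma~\ref{lem:apriori}~(3) gives
\begin{align}\label{eq:small}
\Pb\Bigl(\inf_{S_j}B^{\R}<\eta2^{jH}\Bigr)\le C\eta.
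\end{align}
Thus $B^{\R}>0$ off the origin. Taking $\eta=2^{-jH/2}$ and using the Borel-Cantelli lemma, we see that $B^{\R}_t\to\infty$ as $|t|\to\infty$.

Put $B^\epsilon=\epsilon^{-H}(B_{\tau+\epsilon\,\cdot}-B_\tau)$. For fixed $\epsilon$, it is the almost sure limit as $l\to\infty$ of the same expression with $\tau$ replaced by the minimizer on $[0,1]\cap\epsilon2^{-l}\Z$. Suppose that this minimizer equals $t$. As in \eqref{eq:palm}, the conditional law is then $\Pb_g$, with $g=0$ on the nonzero points of $2^{-l}\Z\cap[-t/\epsilon,(1-t)/\epsilon]$. Hence the laws of $B^\epsilon$ are tight. Let $\psi$ be continuous and supported in $[\eta,1-\eta]$, with $|\psi|\le1$. Lemma~\ref{lem:forget} shows that for bounded test functions $\Phi$ and $2^N\le\eta/\epsilon$,
\begin{align}\label{eq:zoom}
\bigl|\E\bigl[\psi(\tau)\{\Phi(B^\epsilon)-\E\Phi(B^{\R})\}\bigr]\bigr|\le C_\Phi2^{-\gamma N/2}.
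\end{align}
Therefore $B^\epsilon\to B^{\R}$ weakly. Replacing $\epsilon$ by a fixed multiple of it shows that $B^{\R}$ is self-similar.

To prove (3), we check that $\tau$ has a density. Let $p_{l,r}=\Pb(B_k\ge0,\,-l\le k\le r)$. This is the probability that the minimizer of $B$ on $\{0,\dots,l+r\}$ is $l$. Hence $(N+1)p_{N,N}\le\sum_{l=0}^Np_{l,N-l}=1$. It follows that the minimizer on $[0,1]\cap\Delta\Z$ takes each value in $[\eta,1-\eta]$ with probability at most $\Delta/\eta$, which gives the claim.

Let $U_\epsilon$ be the fractional part of $-\tau/\epsilon$. Apply \eqref{eq:zoom} to $\psi(t)e^{2\pi\mathrm{i}kt/\epsilon}$, $k\in\Z$, and use the Riemann-Lebesgue lemma. We get $(B^\epsilon,U_\epsilon)\to(B^{\R},U)$ weakly, with independent components. Now $D_\epsilon([0,1];B)$ is the minimum of $B^\epsilon$ over the points of $U_\epsilon+\Z$ in $([0,1]-\tau)/\epsilon$. On this interval $B^\epsilon$ also satisfies \eqref{eq:small}, by Lemma~\ref{lem:apriori}~(3) and the approximation above. So distant shells do not contribute, and $D_\epsilon([0,1];B)\to\min_kB^{\R}_{k+U}$ weakly. Theorem~\ref{thm:D} identifies this limit with $V$.
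\end{proof}

\subsection{Proof of the key lemmas}\label{sec:key}

For a finitely supported function $a$ on $\R\setminus\{0\}$, we write $\|a\|^2=\sum_{s,t}a_sa_tR(s,t)$.

\begin{proof}[Proof of Lemma~\ref{lem:force}]
We first show that the constraints exert little force where the mean is large. By \eqref{eq:osc}, there is $C_0$ such that $\Pb_g(B\ge m-C_02^{jH}\text{ on }S_j)\ge1/2$. Let $v_t=(m_t-C_02^{jH}-g_t)^+$ on $\T(g)\cap S_j$, and $v_t=0$ elsewhere. Then $p(g+v)\ge p(g)/2$. On the other hand, $\log p$ is concave on $\R^{\T(g)}$ by Proposition~\ref{prop:lc}~(1), so
\[
\log p(g+v)\le\log p(g)-\sum_t\lambda_tv_t.
\]
Thus $\sum_t\lambda_tv_t\le\log2$. Since $m_t\le v_t+(C_0+2)2^{jH}$ on $\T(g)\cap S_j$, we obtain
\begin{align}\label{eq:energy}
\sum_{t\in S_j}\lambda_tm_t\le C(1+\Lambda_j).
\end{align}

Fix $k\in\Z$. For a small $\epsilon>0$, put $\omega_j=2^{-\epsilon|j-k|}$, and $a_t=\omega_j\lambda_t$ for $t\in S_j$. Let $Q=\sum_j\omega_j^2\Lambda_j^2$, which is finite. By \eqref{eq:mean} and \eqref{eq:R},
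\begin{align*}
\sum_j\omega_j^2\sum_{t\in S_j}\lambda_tm_t
&=\sum_{i,j}\frac{\omega_j}{\omega_i}\sum_{s\in S_i,\,t\in S_j}a_sa_tR(s,t)\\
&\ge\|a\|^2-C\sum_{i,j}2^{-\kappa|i-j|}\bigl(2^{\epsilon|i-j|}-1\bigr)\,\omega_i\Lambda_i\,\omega_j\Lambda_j.
\end{align*}
As $a\ge0$, Lemma~\ref{lem:spec}~(2) gives $\|a\|^2\ge cQ$. The last sum is at most $Q\sum_{l\in\Z}2^{-\kappa|l|}(2^{\epsilon|l|}-1)$. We can therefore fix $\epsilon$, depending only on $H$, so that the right-hand side is at least $cQ/2$. Then \eqref{eq:energy} and the Cauchy-Schwarz inequality yield
\[
Q\le C\sum_j\omega_j^2(1+\Lambda_j)\le C(1+Q^{1/2}).
\]
Hence $\Lambda_k^2\le Q\le C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cov}]
Let $\T\subset\R\setminus\{0\}$ be a finite set containing $\T(g)$ and the times on which $\Phi$ and $\Psi$ depend. Let $\Sigma=(R(s,t))_{s,t\in\T}$, which is positive definite. By mollification, which does not increase the seminorms, we may assume that $\Phi$ and $\Psi$ are smooth.

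Take a smooth convex function $v$ with bounded derivatives, which vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. Set
\[
\mathcal U(x)=\tfrac12\,x\cdot\Sigma^{-1}x+N\sum_{t\in\T(g)}v(g_t-x_t),\qquad x\in\R^{\T}.
\]
The probability measures $\mu\propto e^{-\mathcal U}dx$ converge, together with their moments, to the law of $B|_{\T}$ under $\Pb_g$ as $N\to\infty$. It suffices to prove the inequality for $\mu$.

Let $u$ be the vector field associated with $\Phi$ in Proposition~\ref{prop:lc}~(3). Let $\omega$ be the diagonal matrix with entries $|t|^\gamma$. We take $w=\omega^2u$ in \eqref{eq:HS}. The gradient term is nonnegative. So is the contribution of $\nabla^2\mathcal U-\Sigma^{-1}$, since this matrix is diagonal with nonnegative entries. Hence
\begin{align}\label{eq:test}
\E_\mu[\Sigma^{-1}u\cdot\omega^2u]\le\E_\mu[\omega\nabla\Phi\cdot\omega u].
\end{align}
The constraints no longer appear in this inequality. Put $a=\omega\Sigma^{-1}u$, so that
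\[
(\omega u)_s=\sum_tR(s,t)|s/t|^\gamma a_t.
\]
Lemma~\ref{lem:spec}~(1) gives
\[
\Sigma^{-1}u\cdot\omega^2u=a\cdot\omega u\ge\tfrac12\|a\|^2,\qquad|(\omega u)_s|\le\tfrac32|s|^H\|a\|.
\]
So \eqref{eq:test} implies $\E_\mu\|a\|^2\le3[\Phi]_+\E_\mu\|a\|$, whence $\E_\mu\|a\|\le3[\Phi]_+$. Finally,
\[
|\Cov_\mu(\Phi,\Psi)|=\bigl|\E_\mu[\omega u\cdot\omega^{-1}\nabla\Psi]\bigr|\le\tfrac32[\Psi]_-\E_\mu\|a\|\le\tfrac92[\Phi]_+[\Psi]_-.\qedhere
\]
\end{proof}

\section{The reflected scheme}\label{sec:refl}

\subsection{Perturbation representation}

This subsection applies to both schemes. Let $\bar Y_k=F(\bar X_k)$. On $\Omega_n$, define the perturbation $h$ by $h_0=0$ and
\[
h_{k+1}-h_k=F(\cA(\bar X_k,z_k,\Delta))-\bar Y_k-(Z_{t_{k+1}}-Z_{t_k}).
\]
Outside $\Omega_n$ we put $h=0$. On $\Omega_n$, the free scheme satisfies $\bar Y_k=Z_{t_k}+h_k$. Since $F(x\vee0)=F(x)\vee0$, induction on $k$ shows that the reflected scheme satisfies
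\begin{align}\label{eq:lindley}
\bar Y_k=Z_{t_k}+h_k+\Bigl(\min_{i\le k}(Z_{t_i}+h_i)\Bigr)^-.
\end{align}
We set $e_k=\Delta^{-H}(Y_{t_k}-\bar Y_k)$.

\begin{remark}[Outline of the proof of Theorem~\ref{thm:refl}]
By \eqref{eq:lindley}, the error has two sources: the minimum is taken over the grid, and the path is perturbed by $h$. Both are of order $\Delta^H$. However, $\Delta^{-H}h$ is asymptotically continuous, so it is almost constant near the minimizer of $Z$. The part of $h$ accumulated before that time cancels in \eqref{eq:lindley}. Each excursion thus starts with the error described by Theorem~\ref{thm:D}, and this error is then transported by the linearized equation.
\end{remark}

\begin{lemma}\label{lem:h}
There is $\delta>0$ with the following properties.
\begin{enumerate}
\item For the free scheme, $\max_k|e_k|=O(\Delta^\delta)$.
\item For the reflected scheme, $e_k=O(1)$ uniformly in $k$, and
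\[
\max_k\Bigl|\Delta^{-H}h_k+\Delta\sum_{i<k}\tilde b'(Y_{t_i})e_i\Bigr|=O(\Delta^\delta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may work on $\Omega_n$. Since $F(\phi(x,z))=F(x)+z$, Hypothesis~\ref{hyp} gives bounded Lipschitz functions $\tilde c_1,\tilde c_2$ such that
\begin{gather*}
F(\cA(\bar X_k,z_k,\Delta))=\bar Y_k+z_k+f_k(\bar Y_k)+r_k,\\
f_k=\tilde b\,\Delta+\tilde c_1z_k\Delta+\tilde c_2z_k^q,\qquad|r_k|\le C\bigl(|z_k|^{q+1}+z_k^2\Delta+\Delta^2\bigr).
\end{gather*}
Therefore
\begin{align}\label{eq:h}
h_{k+1}-h_k=f_k(\bar Y_k)-f_k(Y_{t_k})+\rho_k,\qquad
\rho_k=f_k(Y_{t_k})+r_k-\int_{t_k}^{t_{k+1}}\tilde b(Y_s)\,ds.
\end{align}
Expand $\tilde b(Y_s)$ around $Y_{t_k}$, and recall that $Y-B$ has bounded variation. For $H/2<\alpha<H$ we get
\[
\rho_k=\tilde c_1(Y_{t_k})z_k\Delta+\tilde c_2(Y_{t_k})z_k^q-\tilde b'(Y_{t_k})\int_{t_k}^{t_{k+1}}(B_s-B_{t_k})\,ds+r'_k,
\]
where $\sum_k|r'_k|=O(\Delta^{(q+1)H-1})+O(\Delta^{2\alpha})+O(\Delta)$. By Lemma~\ref{lem:sum}, the partial sums of the first and third terms are $O(\Delta^{H+\kappa-\epsilon})$, and those of the second are $O(\Delta^{qH-1+\kappa-\epsilon})$. All these exponents exceed $H$ for small $\epsilon$. For the last one, use $qH>1$ if $H\le1/2$ and $q\ge3$ if $H>1/2$. Hence $\max_k|\sum_{i<k}\rho_i|=O(\Delta^{H+\delta})$.

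On $\Omega_n$ the Lipschitz constant of $f_k$ is at most $C\Delta$. Thus
\begin{align}\label{eq:gronwall}
\Delta^{-H}\max_{i\le k}|h_i|\le C\Delta\sum_{i<k}|e_i|+O(\Delta^\delta),
\end{align}
with a remainder independent of $k$. For the free scheme $e_k=-\Delta^{-H}h_k$, and (1) follows from Gronwall's inequality.

For the reflected scheme, \eqref{eq:lindley} gives
\[
|e_k|\le D_\Delta([0,t_k];Z)+2\Delta^{-H}\max_{i\le k}|h_i|.
\]
By Theorem~\ref{thm:D}, \eqref{eq:gronwall} and Gronwall's inequality for the $L^p$ norms, $e_k=O(1)$. Taylor's formula now yields
\[
\Delta^{-H}\{f_k(\bar Y_k)-f_k(Y_{t_k})\}=-\Delta\,\tilde b'(Y_{t_k})e_k+O(\Delta^{1+H})+O(\Delta^{qH}).
\]
Summing \eqref{eq:h}, we obtain (2), possibly with a smaller $\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:refl}}

Fix $t\in(0,1]$ and put $K=\lfloor nt\rfloor$. The function $x\mapsto\Pb(\min_{[0,t]}B\ge-x)$ is positive and log-concave on $(0,\infty)$, hence continuous. Also $\min_{[0,t]}B<0$ almost surely. By Lemma~\ref{lem:girsanov}, it follows that $\min_{[0,t]}Z\ne0$ almost surely.

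Consider first the event $\{\min_{[0,t]}Z>0\}$, where $\Theta_t=0$. Since $\max_k|h_k|\to0$ in probability, we have $e_k=-\Delta^{-H}h_k$ for all $k\le K$, except on an event of vanishing probability. Lemma~\ref{lem:h}~(2) and Gronwall's inequality give $e_K\to0$ in probability on this event.

On $\{\min_{[0,t]}Z<0\}$, the time $\ell_t\in(0,t)$ is the unique minimizer of $Z$ on $[0,t]$. Let $\eta>0$, restrict to $\{\ell_t+2\eta<t\}$, and put $k_0=\lceil n(\ell_t+\eta)\rceil$. Except on an event of vanishing probability, the minima of $Z_{t_i}$ and of $Z_{t_i}+h_i$ over $i\le K$ are negative and are attained where $|t_i-\ell_t|\le\eta$. Their difference
\[
h_*=\min_{i\le K}(Z_{t_i}+h_i)-\min_{i\le K}Z_{t_i}
\]
then lies between two values of $h$ on this window. For $k_0\le k\le K$, \eqref{eq:lindley} and Lemma~\ref{lem:h}~(2) give
\[
e_k=D_\Delta([0,t];Z)+\Delta^{-H}(h_*-h_k)=D_\Delta([0,t];Z)+\Delta\sum_{k_0\le i<k}\tilde b'(Y_{t_i})e_i+r_k,
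\]
where
\[
\max_k|r_k|\le C(\eta+\Delta)^{1/2}\Bigl(\Delta\sum_{i<n}e_i^2\Bigr)^{1/2}+O(\Delta^\delta).
\]
We solve this linear recursion, let $n\to\infty$, and then let $\eta\to0$. It follows that
\[
e_K-D_\Delta([0,t];Z)\exp\Bigl(\int_{\ell_t}^t\tilde b'(Y_u)\,du\Bigr)\to0
\]
in probability on $\{\min_{[0,t]}Z<0\}$. Applying $G$ and combining the two cases, we obtain
\begin{align}\label{eq:main}
\mathcal E^n_t-\Theta_tD_\Delta([0,t];Z)\to0\quad\text{in probability}.
\end{align}

Let $s_0=0$ and $I_j=[s_{j-1},s_j]$. If the minimizer of $Z$ on $[0,s_i]$ lies in $I_j$, then $D_\Delta([0,s_i];Z)=D_\Delta(I_j;Z)$ for large $n$. Two of the times $s_i$ after the first zero of $X$ give the same $j$ exactly when they have the same last zero, that is, when they lie in the same excursion. The weak convergence now follows from \eqref{eq:main} and Theorem~\ref{thm:D} applied to $Z$. The $L^p$ bound follows from Lemma~\ref{lem:h}~(2). It gives uniform integrability, and the last assertion follows by Taylor's formula.\qed

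\section{The minimum and absorption}\label{sec:kill}

In this section $Y=Z$ and $\bar X$ is the free scheme. We write
\[
M=\min_{[0,1]}Y,\qquad M_n=\min_{k\le n}Y_{t_k},\qquad D_n=\Delta^{-H}(M_n-M).
\]

\begin{proof}[Proof of Theorem~\ref{thm:min}]
By Lemma~\ref{lem:h}~(1), $\Delta^{-H}(\min_k\bar Y_k-M)=D_n+O(\Delta^\delta)$. The map $G$ is increasing and Lipschitz, and $G'(M)=\sigma(\min_{[0,1]}X)$. The assertion follows from Theorem~\ref{thm:D}.
\end{proof}

For absorption we must deal with an indicator function. We remove it by an integration by parts, localized as in Florit-Nualart \cite{FN}. The point is that the same weight works for $M$ and for every $M_n$.

\begin{lemma}\label{lem:ibp}
Let $\tilde f\in C^1_{\rm bdd}$ and $x_0<y$. There is $\Xi\in L^2$ such that, for all $x<x_0$ and all $M_*\in\{M,M_1,M_2,\dots\}$,
\[
\E[\tilde f(Y_1);M_*\le x]=\E[(x-M_*)^+\,\Xi].
\]
\end{lemma}

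\begin{proof}
Take $\alpha$ as in \eqref{eq:CM} and an integer $p$ with $(2p-1)\alpha>3$. Set
\[
N_t=\int_0^t\int_0^s(Y_s-Y_{s-u})^{2p}u^{-3}\,du\,ds.
\]
Then $\|\dot N\|_\alpha\le C\|Y\|_\alpha^{2p}$, and $|Y_t-y|^{2p}\le CN_t$ by the Garsia-Rodemich-Rumsey inequality. We can thus choose $\chi\in C^\infty_{\rm bdd}$ with $\chi(0)=0$ such that $\theta_t=\chi(N_t)$ equals $1$ whenever $Y_t\le x_0$. Put
\[
k_t=\theta_t-\int_0^t\tilde b'(Y_s)\theta_s\,ds.
\]
This process is adapted, and $\|k\|_\CM$ has all moments by \eqref{eq:CM}. Differentiating \eqref{eq:Z}, we see that the derivative of $Y$ in the direction $k$ is $\theta$.

Let $\psi$ be a Lipschitz $C^1$ function vanishing on $[x_0,\infty)$. The variables $Y_1$ and $M_*$ are Lipschitz functions of $B$, hence Malliavin differentiable. The derivative of $M_*$ in the direction $k$ is the value of $\theta$ at the minimizer. This value is $1$ if $\psi'(M_*)\ne0$. The duality formula gives
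\[
\E\bigl[\tilde f'(Y_1)\theta_1\psi(M_*)+\tilde f(Y_1)\psi'(M_*)\bigr]=\E\bigl[\tilde f(Y_1)\psi(M_*)\boldsymbol\delta(k)\bigr].
\]
Let $-\psi'$ decrease to $\one_{(-\infty,x]}$. We obtain the assertion with $\Xi=\tilde f'(Y_1)\theta_1-\tilde f(Y_1)\boldsymbol\delta(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kill}]
By linearity we may assume $f\ge0$. Let $\tilde f=f\circ G$ and $\tilde u=u\circ G$. Let $x=F(a)$ and fix $x_0\in(x,y)$. Since $M$ has no atoms, Lemma~\ref{lem:ibp} shows that $\tilde u$ is $C^1$ on $(-\infty,x_0)$, with $\tilde u'(x)=-\E[\Xi;M<x]$.

Let $x_n=x+\beta\Delta^H+o(\Delta^H)$ be deterministic. By the same lemma,
\[
\Delta^{-H}\bigl\{\E[\tilde f(Y_1);M_n>x_n]-\tilde u(x)\bigr\}
=\E\Bigl[\Delta^{-H}\bigl\{(x-M)^+-(x_n-M_n)^+\bigr\}\,\Xi\Bigr].
\]
The factor in front of $\Xi$ is bounded by $C+D_n$ in absolute value. It differs from $(D_n-\beta)\one_{\{M<x\}}$ by a term which tends to zero almost surely. By Theorem~\ref{thm:D}, the right-hand side converges to
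\[
(\beta_H-\beta)\E[\Xi;M<x]=(\beta-\beta_H)\tilde u'(x)=(\beta-\beta_H)\sigma(a)u'(a).
\]

By Lemma~\ref{lem:h}~(1), $\max_k|\bar Y_k-Y_{t_k}|\le\Delta^{H+\delta/2}$ outside an event of probability at most $C\Delta$. Up to $o(\Delta^H)$, the expectation in the theorem therefore lies between the values of $\E[\tilde f(Y_1);M_n>x_n]$ for
\[
x_n=F(a+\beta\sigma(a)\Delta^H)\pm\Delta^{H+\delta/2}.
\]
Both choices are of the form $x+\beta\Delta^H+o(\Delta^H)$, and the theorem follows.
\end{proof}

\appendix

\section{Gaussian analysis}\label{app:gauss}

We first state the known results on log-concave measures used above. Assertion (1) is Pr\'ekopa's theorem; see \cite{BL}. Assertion (2) is \cite[Theorem~5.1]{BL}. Assertion (3) is the Helffer-Sj\"ostrand formula \cite{HS}; see also \cite{NS}.

\begin{proposition}\label{prop:lc}
Let $\mathbf x$ be a nondegenerate centered Gaussian vector in $\R^d$, and let $K\subset\R^d$ be a closed convex set with nonempty interior.
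\begin{enumerate}
\item The function $g\mapsto\Pb(\mathbf x\in g+K)$ is log-concave.
\item For every linear functional $l$ and $p\ge1$, the centered $p$-th absolute moment of $l(\mathbf x)$ given $\mathbf x\in K$ is at most $\E|l(\mathbf x)|^p$.
\item Let $\mathcal U$ be smooth with $cI\le\nabla^2\mathcal U\le CI$, and let $\mu\propto e^{-\mathcal U}dx$. Let $\Phi,\Psi$ be smooth with bounded gradients. Then $\Cov_\mu(\Phi,\Psi)=\E_\mu[u\cdot\nabla\Psi]$, where $u$ is the unique element of the Sobolev space $H^1(\mu;\R^d)$ such that
\begin{align}\label{eq:HS}
\E_\mu\Bigl[\sum_i\nabla u_i\cdot\nabla w_i+(\nabla^2\mathcal U)u\cdot w\Bigr]=\E_\mu[\nabla\Phi\cdot w]
\quad\text{for all }w\in H^1(\mu;\R^d).
\end{align}
\end{enumerate}
\end{proposition}

Next we prove the two properties of $R$ which entered the key lemmas. Recall that $\|a\|^2=\sum_{s,t}a_sa_tR(s,t)$.

\begin{lemma}\label{lem:spec}
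There are $\gamma\in(0,\kappa)$ and $c>0$ such that the following hold for all finitely supported real functions $a,a'$ on $\R\setminus\{0\}$.
\begin{enumerate}
\item $\bigl|\sum_{s,t}a_sa'_tR(s,t)(|s/t|^\gamma-1)\bigr|\le\frac12\|a\|\|a'\|$.
\item If $a\ge0$, then $\|a\|^2\ge c\sum_j\bigl(2^{jH}\sum_{t\in S_j}a_t\bigr)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The harmonizable representation of fBm reads
\[
R(s,t)=c_H\int_0^\infty\bigl\{(1-\cos su)(1-\cos tu)+\sin su\,\sin tu\bigr\}u^{-2H-1}\,du.
\]
For $0<\operatorname{Re}z<1$ we have the classical integrals
\begin{align*}
\cM_0(z)&=\int_0^\infty(1-\cos u)u^{-z-1}\,du=\frac{\pi}{2\Gamma(1+z)\sin(\pi z/2)},\\
\cM_1(z)&=\int_0^\infty(\sin u)\,u^{-z-1}\,du=\frac{\pi}{2\Gamma(1+z)\cos(\pi z/2)},
\end{align*}
where $\Gamma$ now denotes the gamma function. Neither function vanishes in this strip.

Let $0\le\gamma\le\kappa/2$. Write $u^{-2H}=u^{-(H-\gamma)}u^{-(H+\gamma)}$ and apply Plancherel's identity in the variable $\log u$. With $\hat a_\nu(x)=\sum_ta_t(\sgn t)^\nu|t|^{H+\mathrm ix}$, we obtain
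\begin{gather*}
\sum_{s,t}a_sa'_tR(s,t)|s/t|^\gamma=\sum_{\nu=0,1}\int_\R f_{\nu,\gamma}(x)\,\hat a_\nu(x)\overline{\hat a'_\nu(x)}\,dx,\\
f_{\nu,\gamma}(x)=\frac{c_H}{2\pi}\cM_\nu(H-\gamma+\mathrm ix)\,\cM_\nu(H+\gamma-\mathrm ix).
\end{gather*}
The function $f_{\nu,0}$ is continuous and strictly positive. By Stirling's formula for $\Gamma'/\Gamma$,
\[
\cM_\nu'(z)/\cM_\nu(z)=-\log(1+|\operatorname{Im}z|)+O(1)
\]
uniformly for $\kappa/2\le\operatorname{Re}z\le1-\kappa/2$. The two logarithms cancel in $\partial_\gamma\log f_{\nu,\gamma}(x)$, so this derivative is bounded uniformly in $x$ and $\gamma$. Hence $|f_{\nu,\gamma}-f_{\nu,0}|\le\frac12f_{\nu,0}$ for small $\gamma>0$. Assertion (1) follows from the Cauchy-Schwarz inequality.

For (2), we use $f_{0,0}(x)\ge c(1-|x|)^+$. This gives
\[
\|a\|^2\ge c\sum_{s,t}a_sa_t|st|^H\mathcal F(\log|s/t|),\qquad\mathcal F(v)=\Bigl(\frac{\sin(v/2)}{v/2}\Bigr)^2.
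\]
All terms are nonnegative, and $\mathcal F(\log|s/t|)\ge1/2$ when $s$ and $t$ lie in the same shell.
\end{proof}

\section{Proof of Theorem~\ref{thm:two}}\label{app:two}

\subsection{Pickands constants}

In this subsection, let
\[
M=\max_\R W,\qquad M_\Delta=\max_{\Delta\Z}W,\qquad Q=\int_\R e^{W_t}\,dt,\qquad Q_\Delta=\Delta\sum_{t\in\Delta\Z}e^{W_t}.
\]
The formulas of Dieker-Yakir \cite{DY} (see also \cite{DEH}) state that, for every $\Delta>0$,
\[
\mathcal H=\E[e^M/Q]=\E[e^M/Q_\Delta],\qquad\mathcal H^\Delta=\E[e^{M_\Delta}/Q_\Delta].
\]
Hence $\Delta^{-H}(\mathcal H-\mathcal H^\Delta)=\E[\Xi_\Delta]$, where $\Xi_\Delta=\Delta^{-H}(e^M-e^{M_\Delta})/Q_\Delta$.

On $[-r,r]$, the function $|t|^{2H}-2R(t,2r)$ is smooth and vanishes at $0$. So $|t|^{2H}$ agrees there with a Cameron-Martin path, and the law of $W$ on $[-r,r]$ is equivalent to that of $\sqrt2B$. We apply Theorem~\ref{thm:D} to $-W$ and let $r\to\infty$. It follows that $\Delta^{-H}(M-M_\Delta)$ converges mixingly to $\sqrt2V$. Since $Q_\Delta\to Q$ almost surely, $\Xi_\Delta$ converges weakly to $\sqrt2\,Ve^M/Q$, with $V$ independent of $W$.

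It remains to bound $\Xi_\Delta$ in $L^2$ for $\Delta\le1/2$. Let $I_j=[j,j+1]$, and let $E_j$ be the event that $M$ is attained in $I_j$. Then
\[
\Xi_\Delta\le2\sum_{j\in\Z}\one_{E_j}\exp(\osc_{I_j}W)\,D_\Delta(I_j;-W).
\]
By Borell's inequality, $\Pb(E_j)\le\Pb(\max_{I_j}W\ge0)\le Ce^{-c|j|^{2H}}$. On $I_j$, the oscillation of $|t|^{2H}$ and the Cameron-Martin norm of its increments are at most $C(1+|j|)^{2H-1}$. The bound on the norm follows from \eqref{eq:CM} for $j\ne-1,0$, and from the previous paragraph otherwise. By Theorem~\ref{thm:D}, the Cameron-Martin formula and H\"older's inequality,
\[
\bigl\|\exp(\osc_{I_j}W)\,D_\Delta(I_j;-W)\bigr\|_{L^4}\le C\exp\bigl(C(1+|j|)^{4H-2}\bigr).
\]
As $4H-2<2H$, the series is bounded in $L^2$ uniformly in $\Delta$. This proves (1).\qed

\subsection{Persistence}

Denote the probability in (2) by $P(T)$. For $1<u\le2$, $x\ge0$ and $N\ge1$, put
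\[
\pi_N(u,x)=\Pb\bigl(B\ge-x\text{ on }[1,u]\bigm|B\ge-x\text{ on }[2^{-N},1]\bigr).
\]
If $x>0$ we also allow $N=\infty$. By self-similarity, $P(uT)/P(T)=\pi_\infty(u,T^{-H})$. All conditioning events have positive probability. Approximating the intervals by finite sets, we may therefore use the lemmas of Section~\ref{sec:cond}.

Lemma~\ref{lem:apriori}~(3) gives $\pi_N(u,x)\ge c$. It also allows us to replace the indicator of the first event by the function \eqref{eq:Psi} with $j=0$, at a cost $C\eta$. Lemma~\ref{lem:forget} and the choice $\eta=2^{-\gamma N/4}$ then yield
\[
|\pi_N(u,x)-\pi_{N'}(u,x)|\le C\bigl(\eta+\eta^{-1}2^{-\gamma N/2}\bigr)\le C2^{-\gamma N/4},\qquad N'\ge N.
\]
In particular, $\pi_N(u,0)$ converges to a limit $\pi(u)\ge c$. Lemma~\ref{lem:apriori}~(2) gives
\[
|\log\pi_N(u,x)-\log\pi_N(u,0)|\le Cx2^{NH}.
\]
Take $x=T^{-H}$ and $2^N$ comparable to $T^{1/2}$. For some $\delta>0$, we obtain
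\[
|\log P(uT)-\log P(T)-\log\pi(u)|\le CT^{-\delta},\qquad1<u\le2.
\]
Molchan \cite{Mo} proved that $\log P(T)/\log T\to H-1$. Taking $T=u^k$ and summing over $k$, we find $\pi(u)=u^{H-1}$. Thus $\varrho(T)=\log(T^{1-H}P(T))$ satisfies $|\varrho(uT)-\varrho(T)|\le CT^{-\delta}$ for $1<u\le2$. Summing over dyadic intervals shows that $\varrho(T)$ has a finite limit, with error $O(T^{-\delta})$. This proves (2).\qed

\end{document}
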